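# Orbit closures and invariant measures on moduli spaces of flat connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\subset U(n)$ be any compact Lie group and let $\Sigma$ be a closed oriented surface of genus $g\ge n^2$. We classify the orbit closures and ergodic invariant measures of the mapping class group on the ordinary and twisted moduli spaces of flat $G$-connections on $\Sigma$. Every orbit closure comes from a union of components of the moduli space of a closed subgroup, and every ergodic measure comes from its symplectic volume. In this range of genera, this solves Goldman's problem on dense orbits. In the same range we prove, for semisimple $G$, Goldman's conjecture that the symplectic forms generate all invariant measurable differential forms.

## 1. Introduction

Let $F$ be the free group on $a_1,b_1,\dots,a_g,b_g$. Put $R=\prod[a_i,b_i]$ and $\pi=F/\langle\langle R\rangle\rangle=\pi_1\Sigma$. For a compact Lie group $G$ and a central element $\beta$, set, as in Jeffrey [J],
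$$Y_\beta(G)=\{\rho\in\operatorname{Hom}(F,G):\rho(R)=\beta\},\qquad M_\beta(G)=Y_\beta(G)/G .$$
For $\beta=1$ this is $\operatorname{Hom}(\pi,G)/G$. For $G=SU(n)$ these are the moduli spaces of semistable bundles with fixed determinant.

The mapping class group $\Gamma\subset\operatorname{Aut}(F)$ of $\Sigma$ minus an open disc fixes $R$. It acts on $M_\beta(G)$ and preserves the symplectic form $\omega$ of [AB, G1, J]. When $\beta=1$, the action factors through $\operatorname{Mod}(\Sigma)$.

### Previous results

Goldman [G3] and Pickrell–Xia [PiX] proved that, for connected $G$, the symplectic volume is ergodic on each component. This describes almost every orbit. Goldman asked for necessary and sufficient conditions for a given orbit to be dense [G4, Problem 2.7].

For $SU(2)$, Previte–Xia [PrX] proved that a dense image implies a dense orbit. There are further results for tori [BF], for $SL_2$ [GT], and for certain $PSL_2(\mathbb R)$-representations of punctured spheres [BFM, BMa]. Cantat–Dupont–Martin-Baillon [CDM] classified orbit closures and invariant measures for the much larger group $\operatorname{Aut}(F_k)$ acting on $G^k$, with $k$ large.

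For surfaces and groups of higher rank, the strongest previous result concerns finite orbits. We will use it.

**Theorem (Landesman–Litt [LL, Theorem 1.2.1]).** *Consider a representation into $GL_n(\mathbb C)$ of the fundamental group of a possibly punctured surface of genus $g\ge n^2$. If its conjugacy class has finite mapping class group orbit, then it has finite image.*

To my knowledge, neither the orbit closures nor the invariant measures were known for any compact simple group of rank at least two, in any genus $g\geq2$.

### New results

For $\rho\in Y_\beta(G)$, let $H_\rho$ be the closure of $\rho(F)$. Let $M_\rho$ be the union of the connected components of $M_\beta(H_\rho)$ that meet the $\Gamma$-orbit of $[\rho]$. Let $\nu_\rho$ be the symplectic volume on $M_\rho$, normalized to have mass one (see §2). Write $\iota:M_\beta(H_\rho)\to M_\beta(G)$ for the natural map.

In all three statements below, $n\ge2$, $g\ge n^2$, and $G\subset U(n)$ is a closed subgroup.

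**Theorem A.**

1. *For every $\rho\in Y_\beta(G)$, the closure of $\Gamma[\rho]$ in $M_\beta(G)$ is $\iota(M_\rho)$.*
2. *The ergodic $\Gamma$-invariant Borel probability measures on $M_\beta(G)$ are exactly the measures $\iota_*\nu_\rho$.*

**Corollary B.** *Let $G$ be connected. The orbit of $[\rho]$ is dense in its component of $M_\beta(G)$ if and only if $\rho$ has dense image. On each component, the normalized symplectic volume is the only invariant probability measure carried by representations with dense image.*

If $G$ is semisimple with simple ideals $\mathfrak g_i$, then $\omega=\sum\omega_i$ accordingly. The next statement is [G4, Conjecture 2.2] for these groups and genera.

**Theorem C.** *Let $G$ be connected and semisimple. Every measurable $\Gamma$-invariant differential form on a component of $M_\beta(G)$ is almost everywhere a polynomial in the $\omega_i$ with constant coefficients.*

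Some relation between $g$ and $G$ is necessary in Theorem A. In every genus $g\ge2$, quantum representations give fixed points of the mapping class group whose image is dense in a large projective unitary group [KS, FL]. I do not claim that $n^2$ is optimal. It is the bound in the theorem of Landesman and Litt.

### Method

A complex structure on $\Sigma$ makes the moduli space Kähler. The Riemannian volume of an invariant real subvariety is then a plurisubharmonic function on the moduli space of curves, so it is constant. This forces the tangent spaces of the subvariety to have the form $H^1(\pi,\mathfrak n)$ for a submodule $\mathfrak n$ of the Lie algebra (§3), and that determines the Zariski closures of orbits (§4). A second use of plurisubharmonicity controls the twist flows (§5). With them we pass to topological closures and to measures (§§6–7).

Several ideas are borrowed. The convexity of the Hodge norm is modelled on Teichmüller dynamics [Fo, Fi]. Recovering a local system from the derivative of its period map through global generation is due to Landesman–Litt–Sawin [LLS]; Lemma 3.2 sharpens their bound $g\ge 2r+2$ in rank $r$ to $g>r$. Approximating twist flows by Dehn twists goes back to [G3].

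## 2. Preliminaries

Fix $n\geq 2$, $g\ge n^2$, and a closed, possibly disconnected subgroup $H\subset U(n)$ with $\beta\in Z(H)$. Put $Y=Y_\beta(H)$. We call $\sigma\in Y$ **dense** if its image is dense in $H$.

"Algebraic" means real algebraic. "Invariant", for objects on $Y$, means invariant under $\Gamma\times H$, which acts by polynomial automorphisms. We use the standard properties of semialgebraic sets [BCR].

Give $\mathfrak h=\operatorname{Lie}H$ the inner product $-\operatorname{tr}(XX')$, and let $\mathfrak z$ be its centre. An $H$-submodule $\mathfrak n\subset \mathfrak h$ is an ideal, so $\mathfrak n=[\mathfrak n,\mathfrak n]\oplus(\mathfrak n\cap\mathfrak z)$.

Orthogonal $\pi$-modules are semisimple, so $H^1(\pi,-)$ is exact on them. The Euler characteristic gives
$$\dim H^1(\pi,V)\ge(2g-2)\dim V. \tag{2.1}$$

### Smooth points

Each $\sigma\in Y$ makes $\mathfrak h$ an orthogonal $\pi$-module $\mathfrak h_\sigma$. Tangent vectors to $H^{2g}$ at $\sigma$ are cocycles $v\in Z^1(F,\mathfrak h_\sigma)$, via $v(\gamma)=\dot\sigma(\gamma)\sigma(\gamma)^{-1}$. The derivative of $\sigma\mapsto\sigma(R)$ is $v\mapsto v(R)$. Its kernel is $Z^1(\pi,\mathfrak h_\sigma)$ and its image is $(\mathfrak h^\sigma)^\perp$, where superscripts denote invariants [G1].

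At every point of $H^{2g}$ the image lies in $(\mathfrak h^H)^\perp$, because $R$ is a product of commutators. By the constant rank theorem, the open subset $Y^s=\{\sigma\in Y:\mathfrak h^\sigma=\mathfrak h^H\}$ is an analytic manifold of dimension
$$d(H)=(2g-1)\dim H+\dim\mathfrak h^H .$$

Let $Y^*\subset Y^s$ consist of those $\sigma$ whose centralizer in $H$ is $Z(H)$ and for which $\operatorname{End}_\pi(\mathfrak h_\sigma)=\operatorname{End}_H(\mathfrak h)$. This set is open, invariant and semialgebraic, and it contains all dense representations. For $\sigma\in Y^*$, the $\pi$-submodules of $\mathfrak h_\sigma$ are exactly the $H$-submodules.

The quotient $M^*=Y^*/H$ is a manifold with tangent spaces
$$W_\sigma=H^1(\pi,\mathfrak h_\sigma),$$
on which $\omega$ is the cup product.

### Hodge metrics

Let $\mathcal T$ be the Teichmüller space of $\Sigma$. For $J\in\mathcal T$ and an orthogonal module $V$, the Hodge norm $\|\cdot\|_J$ of a class in $H^1(\pi,V)$ is the least $L^2$ norm of a closed form representing it. A $k$-quasiconformal map changes $L^2$ norms of one-forms by a factor at most $\sqrt k$. Hence, for $u\neq0$,
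$$\big|\log\|u\|_J-\log\|u\|_{J'}\big|\le d_{\mathcal T}(J,J'). \tag{2.2}$$

Each $J$ thus gives a Riemannian metric on $M^*$ compatible with $\omega$. An element $\varphi\in\Gamma$ carries the metric of $J$ to that of $\varphi J$.

**Lemma 2.1.** *If $X\subset Y^*$ is an $H$-invariant semialgebraic submanifold, then $X/H$ has finite volume for each Hodge metric.*

*Proof.* Fix a compactly supported smooth function $\psi$ on the universal cover of $\Sigma$ whose translates sum to $1$. A cocycle $v$ is represented by the form $d\sum_\gamma\psi(\gamma^{-1}x)v(\gamma)$. Only finitely many $\gamma$ contribute on a fundamental domain. So the Hodge norm of $[v]$ is at most a constant, independent of $\sigma$, times the length of $v$ as a tangent vector to $H^{2g}$.

Choose a semialgebraic subset of $X$ meeting each $H$-orbit once. It is bounded and has dimension $\dim X/H$, so it has finite volume in that dimension. It maps onto $X/H$ with bounded derivative. ∎

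In particular the symplectic volume $\nu$ of $M^*$ is finite. We also write $\nu$ for its $H$-invariant lift to $Y^*$, which is a smooth positive invariant measure. For dense $\rho$, the measure $\nu_\rho$ is the normalized restriction of $\nu$ to $M_\rho\cap M^*$.

### Dense representations

By the Peter–Weyl theorem, $\sigma$ fails to be dense exactly when it fixes a nonzero vector in a nontrivial irreducible representation of $H$. So the non-dense representations form a countable union of invariant algebraic sets.

**Lemma 2.2.** *Let $Y_1$ be a connected component of $Y$ containing a dense representation. The dense representations form a connected, dense subset of $Y_1$ of full $\nu$-measure.*

*Proof.* The extended moduli space construction ([J, §5], [H]) makes a neighbourhood of $Y$ in $H^{2g}$ a Hamiltonian $H^\circ$-manifold with zero level $Y$. That construction uses only an invariant inner product and the Maurer–Cartan identities, so it applies to our $H$. Nondegeneracy along $Y$ follows from Poincaré duality and the moment map identity.

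Each connected component of a symplectic quotient by a compact group has an open stratum that is connected and dense [SL, §5]. Its preimage in $Y_1$ has constant stabilizer dimension and meets $Y^s$, so it lies in $Y^s$. Thus $Y^s\cap Y_1$ is a connected manifold, dense in $Y_1$.

All points of $Y_1$ induce the same surjection $F\to H/H^\circ$. Suppose $\sigma\in Y^s\cap Y_1$ has image closure $H_1\ne H$. Then $\dim H_1<\dim H$, and $\mathfrak h_1^{H_1}\subset\mathfrak h^\sigma=\mathfrak h^H$. The point $\sigma$ lies in the image of the manifold $H\times_{H_1}Y^s(H_1)$, whose dimension is
$$\dim H-\dim H_1+d(H_1)\le d(H)-(2g-2).$$
There are countably many conjugacy classes of closed subgroups $H_1$. In a connected manifold, the complement of countably many smooth images of codimension at least two has full measure, and it is path connected by transversality. ∎

## 3. Plurisubharmonicity

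Call an orthogonal $\pi$-module $V$ **small** if every irreducible constituent of $V\otimes\mathbb C$ has dimension less than $g$. Since $\mathfrak h\otimes\mathbb C\subset\mathbb C\oplus\mathfrak{sl}_n(\mathbb C)$, both $\mathfrak h_\sigma$ and $\mathfrak h_\sigma\oplus\mathfrak h_\sigma$ are small.

For $J\in\mathcal T$, write $C$ for the corresponding curve and $K$ for its canonical bundle.

**Lemma 3.1.** *Let $C$ be non-hyperelliptic and $p\in C$. Let $\mathcal F$ be a vector bundle of rank $k$, all of whose quotient bundles have degree $\geq0$. Then $h^0(\mathcal F(p))\le\deg\mathcal F+k$, with strict inequality if $\deg\mathcal F>0$.*

*Proof.* Induct on $k$. If $h^0(\mathcal F(p))\le k$, there is nothing to prove. Otherwise $\mathcal F$ has a nonzero section, hence a line subbundle $\mathcal L$ of degree $\ge0$.

Line bundles of degree one or two on $C$ have $h^0\le1$. So $h^0(\mathcal L(p))\le\deg\mathcal L+1$, strictly if $\deg\mathcal L>0$. Add this to the inequality for $\mathcal F/\mathcal L$. ∎

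**Lemma 3.2.** *If $V$ is small, there is $J\in\mathcal T$ for which $V\otimes K$ is globally generated.*

*Proof.* It suffices to show, for each irreducible unitary constituent of rank $r<g$, that global generation fails only on a proper analytic subset of $\mathcal T$. The trivial constituent gives $K$, which is always globally generated.

For any other constituent, the associated holomorphic bundle $E$ is stable of degree zero [NS], and $H^0(E^\vee)=0$. So $E\otimes K$ fails to be generated at $p$ exactly when $H^0(E^\vee(p))\ne0$. This defines a closed analytic subset $Z$ of the Teichmüller space of pointed curves $(C,p)$. Its image in $\mathcal T$ is analytic, since the projection is proper.

Suppose the image is all of $\mathcal T$. Then $Z$ contains a locally closed complex submanifold $Z'$, of codimension at most one in the pointed Teichmüller space, on which $C$ is non-hyperelliptic and $h^0(E^\vee(p))$ is constant. Fix $(C,p)\in Z'$ and $0\ne s\in H^0(E^\vee(p))$. Using the flat connection $\nabla$, define
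$$q:H^0(E\otimes K(-p))\to H^0(K^2(p)),\qquad q(\alpha)=\langle\alpha,\nabla s\rangle .$$
The target is the cotangent space of the pointed Teichmüller space.

We claim that $q(\alpha)$ annihilates the tangent space of $Z'$. Represent a path in $Z'$ by complex structures that are constant near $p$, with initial velocity a Beltrami differential $\kappa$. Since $h^0$ is constant, $s$ extends to a smooth family $s_t$. Differentiating the Cauchy–Riemann equation gives $\bar\partial\dot s=\kappa\nabla s$. The $(1,0)$-form $\langle\alpha,\dot s\rangle$ is smooth, because the zero of $\alpha$ cancels the pole of $\dot s$. Therefore
$$\int_C\kappa\, q(\alpha)=\pm\int_C d\langle\alpha,\dot s\rangle=0 .$$
This proves the claim, and so $q$ has rank at most one.

The section $s$ has a pole, so $\nabla s\ne0$. Let $E'\subset E$ be the subbundle of rank $r-1$ annihilated by $\nabla s$, and put $\mathcal F=E'^\vee$. Then $\ker q=H^0(E'\otimes K(-p))$. Riemann–Roch gives
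$$h^0(E\otimes K(-p))\ge r(g-2)+1,$$
$$h^0(E'\otimes K(-p))=(r-1)(g-2)-\deg\mathcal F+h^0(\mathcal F(p)).$$
Hence $g-2\le h^0(\mathcal F(p))-\deg\mathcal F$.

If $r=1$, the right side is zero, which is impossible. If $r\ge2$, then $\mathcal F$ is a proper nonzero quotient of the stable bundle $E^\vee$. Lemma 3.1 bounds the right side by $r-2$, contradicting $r<g$. ∎

**Proposition 3.3.** *Let $V$ be small, let $U\subset W=H^1(\pi,V)$ be a real subspace, and let $\xi$ span $\Lambda^{\dim U}U$. Then $f(J)=\log\|\xi\|_J$ is plurisubharmonic on $\mathcal T$. If $f$ is pluriharmonic, then $U=H^1(\pi,V')$ for a submodule $V'\subset V$.*

*Proof.* We have $W_{\mathbb C}=H^{1,0}\oplus H^{0,1}$, with $H^{1,0}=H^0(V\otimes K)$. These decompositions define the holomorphic period map from $\mathcal T$ to the Siegel space of $(W,\omega)$. By Griffiths' formula, its derivative along a Beltrami differential $\kappa$ is the map $\theta_\kappa:H^{1,0}\to H^{0,1}$ given, up to a fixed nonzero constant, by
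$$\omega(\theta_\kappa\alpha,\alpha')=\int_C\kappa\,(\alpha,\alpha'). \tag{3.1}$$
Here $(\alpha,\alpha')\in H^0(K^2)$ is formed with the complex bilinear extension of the inner product of $V$. Extend $\theta_\kappa$ by zero on $H^{0,1}$, and put $S_\kappa=\theta_\kappa+\overline{\theta_\kappa}$. This is a real operator, symmetric for the Hodge inner product.

Up to a fixed rescaling of $\kappa$, the geodesic of Siegel space in this direction is the family of norms $\|e^{tS_\kappa}\cdot\|_J$. Let $P$ be the orthogonal projection onto $U$, and normalize $\|\xi\|_J=1$. For symmetric $S$,
$$\frac{d^2}{dt^2}\Big|_{0}\log\|e^{tS}\xi\|=2\big(\|S\xi\|^2-\langle S\xi,\xi\rangle^2\big)=2\|(1-P)SP\|_{HS}^2 .$$
Siegel space is Kähler. So the Levi form of $f$ on $\kappa$ is a positive multiple of
$$\|(1-P)S_\kappa P\|_{HS}^2+\|(1-P)S_{i\kappa}P\|_{HS}^2 .$$
Thus $f$ is plurisubharmonic.

Suppose $f$ is pluriharmonic, and choose $J$ as in Lemma 3.2. Then $P$ commutes with every $S_\kappa$, hence with every $\theta_\kappa=\frac12(S_\kappa-iS_{i\kappa})$. By (3.1) and global generation, the common kernel of the $\theta_\kappa$ is $H^{0,1}$. So the real operator $P$ preserves the Hodge decomposition. Being orthogonal, it is then self-adjoint for $\omega$. Now (3.1) gives
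$$(P\alpha,\alpha')=(\alpha,P\alpha')\quad\text{in }H^0(K^2).$$

By global generation, $\alpha(p)=0$ implies $(P\alpha)(p)=0$. Hence $P$ acts on $H^{1,0}$ through a holomorphic endomorphism $\phi$ of $V\otimes\mathcal O_C$, symmetric for the bilinear form. Holomorphic endomorphisms of a unitary flat bundle on $C$ are flat, so $\phi\in\operatorname{End}_\pi(V_{\mathbb C})$.

Since $P$ is Hermitian, $\phi$ and $\phi^*$ agree on $H^{1,0}$, so $\phi=\phi^*$. A symmetric Hermitian operator is real. The real operators $P$ and $\phi$ agree on $H^{1,0}$, hence on $W$. Therefore $U=H^1(\pi,\phi V)$. ∎

We use the following classical fact.

**(L)** *Every continuous $\operatorname{Mod}(\Sigma)$-invariant plurisubharmonic function on $\mathcal T$ is constant.*

Indeed, for $g\ge3$ the boundary of the Satake compactification of the moduli space of curves has codimension two. So any two points of that moduli space lie on a connected complete curve [HM, Chapter 2], and the maximum principle applies.

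**Proposition 3.4.**

(i) *Let $X\subset Y^*$ be an invariant semialgebraic submanifold. For every $\sigma\in X$ there is an $H$-submodule $\mathfrak n\subset\mathfrak h$ with $T_{[\sigma]}(X/H)=H^1(\pi,\mathfrak n_\sigma)$.*

(ii) *Let $\Gamma$ act on a finite measure space $(\Omega,m)$, preserving $m$. Let $x\mapsto[\sigma_x]\in M^*$ be an equivariant measurable map. Let $U_x\subset W_{\sigma_x}^{\oplus l}$, with $l=1$ or $2$, be an equivariant measurable family of subspaces. Then for almost every $x$ we have $U_x=H^1(\pi,V')$ for a submodule $V'\subset\mathfrak h_{\sigma_x}^{\oplus l}$.*

*Proof.* Fix $J_0$. In (i), let $\Omega=X/H$, let $m$ be its Riemannian measure for $J_0$, and let $U_x$ be its tangent spaces. The measure $m$ is finite by Lemma 2.1.

In both cases let $\xi_x$ span the top exterior power of $U_x$, and put
$$f_x(J)=\log\big(\|\xi_x\|_J/\|\xi_x\|_{J_0}\big).$$
These functions are plurisubharmonic, and they are uniformly Lipschitz by (2.2).

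(i) The volume of $X/H$ for $J$ is $\int e^{f_x(J)}dm(x)$. It is continuous, plurisubharmonic and $\Gamma$-invariant, so it is constant by (L).

On any closed holomorphic disc, the boundary mean of $e^{f_x}$ minus its central value is a nonnegative continuous function of $x$ with integral zero. Hence every $e^{f_x}$ is pluriharmonic. In the identity
$$i\partial\bar\partial e^f=e^f\,(i\partial\bar\partial f+i\partial f\wedge\bar\partial f)$$
both terms on the right are nonnegative, so every $f_x$ is constant. Apply Proposition 3.3.

(ii) Put $u(J)=\int f_x(J)\,dm(x)$. Equivariance gives $f_{\varphi x}(\varphi J)-f_{\varphi x}(\varphi J_0)=f_x(J)$. Hence $u(\varphi J)=u(J)+u(\varphi J_0)$, and $\varphi\mapsto u(\varphi J_0)$ is a homomorphism $\operatorname{Mod}(\Sigma)\to\mathbb R$. It vanishes, because $\operatorname{Mod}(\Sigma)$ has finite abelianization.

So $u$ is constant by (L). The mean value argument, applied to a countable dense family of coordinate discs, shows that almost every $f_x$ is pluriharmonic. Apply Proposition 3.3. ∎

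## 4. Invariant subvarieties

**Proposition 4.1.** *If $\rho\in Y$ is dense, every invariant semialgebraic subset of $Y$ containing $\rho$ is a neighbourhood of $\rho$ in $Y$.*

*Proof.* Let $X$ be the Zariski closure of the $(\Gamma\times H)$-orbit of $\rho$. No invariant semialgebraic set of dimension less than $\dim X$ contains $\rho$, since its Zariski closure would contain $X$. This has two consequences. First, $\rho$ is a nonsingular point of $X$. Second, since boundaries have smaller dimension, every invariant semialgebraic subset of $X$ containing $\rho$ is a neighbourhood of $\rho$ in $X$. It remains to show that $X$ is a neighbourhood of $\rho$ in $Y$.

Apply Proposition 3.4(i) to $X_{\rm reg}\cap Y^*$. There is an $H$-submodule $\mathfrak n$ such that
$$T_\sigma X=Z^1(\pi,\mathfrak n_\sigma)+B^1(\pi,\mathfrak h_\sigma) \tag{4.1}$$
holds at $\sigma=\rho$. For this fixed $\mathfrak n$, condition (4.1) is invariant and semialgebraic. So it holds on an invariant semialgebraic open neighbourhood $X'$ of $\rho$ in $X_{\rm reg}\cap Y^*$. We must prove that $\mathfrak n=\mathfrak h$.

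*Step 1: $\mathfrak n$ is the Lie algebra of a closed subgroup.* It suffices to show that $\mathfrak n_0=\mathfrak n\cap\mathfrak z$ is the Lie algebra of a subtorus of $T=H^\circ/[H^\circ,H^\circ]$.

Let $\gamma_1,\dots,\gamma_k$ generate $F_0=\rho^{-1}(H^\circ)$. Let $O$ be a connected semialgebraic open neighbourhood of $\rho$ in $X'$. All $\sigma\in O$ induce the same map to $H/H^\circ$, and so the same action on $\mathfrak z$. Consider
$$\chi:O\to T^k,\qquad\chi(\sigma)=(\sigma(\gamma_i))_i .$$
Coboundaries with values in $\mathfrak z$ vanish on $F_0$. By (4.1), the image of $d\chi$ is therefore the constant subspace
$$\mathfrak l=\{(v(\gamma_i))_i:v\in Z^1(\pi,\mathfrak n_0)\}.$$

So $\chi(O)$ is an open piece of a coset of $\exp\mathfrak l$. It is semialgebraic of dimension $\dim\mathfrak l$. Its Zariski closure has the same dimension, and by analytic continuation contains the closure of the whole coset. Hence $\exp\mathfrak l$ is a subtorus.

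The product of its $k$ coordinate projections is a subtorus of $T$. Its Lie algebra $\mathfrak l'\subset\mathfrak n_0$ is spanned by the values $v(\gamma)$ with $v\in Z^1(\pi,\mathfrak n_0)$ and $\gamma\in F_0$. It is a submodule, because $v(\eta\gamma\eta^{-1})=\eta\cdot v(\gamma)$.

Let $V$ be the orthogonal complement of $\mathfrak l'$ in $\mathfrak n_0$. Every $V$-valued cocycle of $\pi$ vanishes on $F_0$. It thus factors through a finite group and is a coboundary. By (2.1), $V=0$. This proves Step 1.

Let $L$ be the closed connected normal subgroup of $H$ with Lie algebra $\mathfrak n$. Let $\bar\rho:F\to\bar H=H/L$ be the induced representation.

*Step 2: the conjugacy class of $\bar\rho$ has finite $\Gamma$-orbit.* Finitely many conjugation-invariant polynomials separate the $\bar H$-orbits in $\bar H^{2g}$. By (4.1), their pullbacks to $X'$ have zero derivative. The set $X'$ has finitely many components and contains $\Gamma\rho$, so these polynomials take finitely many values on $\Gamma\bar\rho$.

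*Step 3: $\bar H$ is finite.* Up to a constant, the trace form is rational on the integral lattice of the central torus of $H^\circ$. So $\mathfrak n^\perp$ is also the Lie algebra of a closed connected normal subgroup $L'$. There is a finite subgroup $\Delta\subset H$ meeting every component of $H$ [BS, Lemme 5.11]. The closed subgroup $H'=L'\Delta$ of $U(n)$ maps onto $\bar H$ with finite kernel.

Since $F$ is free, $\bar\rho$ lifts to $\rho':F\to H'$. Each homomorphism $F\to\bar H$ has only finitely many lifts. By Step 2, the conjugacy class of $\rho'$ has finite orbit under the mapping class group of the once-punctured surface.

By the theorem of Landesman and Litt, $\rho'$ has finite image. Since $\bar\rho$ has dense image, $\bar H$ is finite. Hence $\mathfrak n=\mathfrak h$. ∎

## 5. Twists

Let $\mathcal S\subset F$ be the set of elements freely homotopic to nonseparating simple closed curves. For $\sigma\in Y$ and $\delta\in\mathcal S$, let $p_\delta$ be the orthogonal projection of $\mathfrak h$ onto $\mathfrak h^{\sigma(\delta)}$. Define
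$$e_\delta:W_\sigma\to\mathfrak h^{\sigma(\delta)},\qquad e_\delta[v]=p_\delta v(\delta).$$
Define $t_\delta:\mathfrak h^{\sigma(\delta)}\to W_\sigma$ by $\omega(t_\delta X,w)=\langle X,e_\delta w\rangle$, and put $N_\delta=t_\delta e_\delta$. Then
$$\omega(N_\delta u,w)=\langle e_\delta u,e_\delta w\rangle. \tag{5.1}$$
So $N_\delta\in\mathfrak{sp}(W_\sigma)$ and $\ker N_\delta=\ker e_\delta$. The operator $N_\delta$ depends only on the conjugacy class of $\delta$. All these maps respect orthogonal decompositions of $\mathfrak h$ into submodules.

After conjugating $\delta$, we may write $\delta=\varphi(a_1)$ with $\varphi\in\Gamma$, and use the coordinates $A_i=\sigma\varphi(a_i)$, $B_i=\sigma\varphi(b_i)$. If $z\in H$ commutes with $A_1$, the **twist** $B_1\mapsto B_1z$ preserves the relation. The Dehn twist along $\delta$ is the case $z=A_1$. By Goldman's formula [G2], the twist by $z=e^{tX}$ has velocity $\pm t_\delta X$ in $W_\sigma$. The same formulas hold in each of the other handles.

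Call $\delta$ **free at $\sigma$** if $e_\delta$ is onto. This is equivalent to injectivity of $t_\delta$. Coboundaries supply all values in $(\mathfrak h^{\sigma(\delta)})^\perp$, so it is also equivalent to surjectivity of $v\mapsto v(\delta)$ from $Z^1(\pi,\mathfrak h_\sigma)$ to $\mathfrak h$.

**Lemma 5.1.** *For every $\sigma\in Y$ and every nonzero $H$-submodule $\mathfrak m\subset\mathfrak h$, some $\delta\in\mathcal S$ is free at $\sigma$ and satisfies $\mathfrak m^{\sigma(\delta)}\neq0$.*

*Proof.* The map $v\mapsto v(R)$ on $Z^1(F,\mathfrak h_\sigma)=\bigoplus_{i=1}^g\mathfrak h^2$ has rank at most $\dim\mathfrak h-\dim\mathfrak h^H\le n^2-1$. Choose a set $I$ of at most $\dim\mathfrak h-\dim\mathfrak h^H$ indices whose summands already give the whole image. Then a cocycle of $\pi$ can take arbitrary values on the $a_j,b_j$ with $j\notin I$. There is at least one such $j$.

Cutting along the $a_i$ gives a holed disc with standard generators $a_1,\ b_1a_1^{-1}b_1^{-1},\ a_2,\dots$. So every nonempty increasing product $a_{j_1}\cdots a_{j_l}$ is simple. It is nonzero in homology, so it lies in $\mathcal S$. If its indices avoid $I$, it is free at $\sigma$.

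If $[\mathfrak m,\mathfrak m]\ne0$, take $\delta=a_j$ with $j\notin I$. This works because every automorphism of a nonzero compact semisimple Lie algebra fixes a nonzero vector [BMo].

Otherwise $\mathfrak m\subset\mathfrak z$. Let $\Pi_1,\dots,\Pi_s$ be the projections onto the joint eigenspaces of $\mathfrak z$ in $\mathbb C^n$. They are permuted by $H$, and the $i\Pi_k$ span a space containing $\mathfrak z$. So some $i\Pi_k$ has nonzero orthogonal projection to $\mathfrak m$, and then so do all its $H$-conjugates.

Since $\mathfrak h$ is block diagonal, $\dim\mathfrak h\le n^2-s(s-1)$. There are therefore at least $\max(1,s(s-1))\geq s$ indices outside $I$. Choose $j_1<\dots<j_s$ among them, and put $c_l=\sigma(a_{j_1}\cdots a_{j_l})$ for $0\le l\le s$.

Two of the projections $c_l^{-1}\Pi_kc_l$ coincide, say for $l<l'$. Take $\delta=a_{j_{l+1}}\cdots a_{j_{l'}}$. Then $\sigma(\delta)$ fixes $i\,c_l^{-1}\Pi_kc_l$, and hence fixes its nonzero projection to $\mathfrak m$. ∎

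**Proposition 5.2.** *Let $\sigma$ be dense.*

(a) *The images of the $N_\delta$, $\delta\in\mathcal S$, span $W_\sigma$.*

(b) *Every subspace of $W_\sigma$ preserved by all $N_\delta$ equals $H^1(\pi,\mathfrak n_\sigma)$ for an $H$-submodule $\mathfrak n$.*

*Proof.* For $\sigma\in Y^*$, let $\mathcal K_\sigma=\bigcap_\delta\ker N_\delta$. Let $\mathcal B_\sigma$ be the space of $\omega$-self-adjoint operators on $W_\sigma$ commuting with all $N_\delta$. By (2.1), $\operatorname{End}_H(\mathfrak h)$ acts faithfully on $W_\sigma$. Consider the property
$$\mathcal K_\sigma=0\quad\text{and}\quad\mathcal B_\sigma\subset\operatorname{End}_H(\mathfrak h). \tag{$*$}$$

*Step 1: $(*)$ holds $\nu$-almost everywhere.* By Proposition 3.4(ii), $\mathcal K_\sigma=H^1(\pi,\mathfrak m_\sigma)$ almost everywhere, for a submodule $\mathfrak m$ depending on $\sigma$. If $\mathfrak m\ne0$, Lemma 5.1 gives $\delta$ such that $e_\delta$ maps this space onto $\mathfrak m^{\sigma(\delta)}\ne0$. This is impossible, so $\mathcal K_\sigma=0$ almost everywhere.

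Where $\mathcal K_\sigma=0$, a finite sum of the forms (5.1) is an inner product. Every $b\in\mathcal B_\sigma$ is symmetric for it. So $\operatorname{tr}(b^2)$ is positive definite on $\mathcal B_\sigma$ and defines a canonical Gaussian measure there. Together with $\nu$, these give a finite $\Gamma$-invariant measure on the space of pairs $([\sigma],b)$.

Apply Proposition 3.4(ii) to the graphs of the operators $b$. Almost every graph equals $H^1(\pi,V')$ with $V'\subset\mathfrak h_\sigma\oplus\mathfrak h_\sigma$. The first projection $V'\to\mathfrak h_\sigma$ induces an isomorphism on $H^1$, so it is an isomorphism by exactness and (2.1). Hence $b\in\operatorname{End}_\pi(\mathfrak h_\sigma)=\operatorname{End}_H(\mathfrak h)$. A linear subspace of full Gaussian measure is the whole space, so Step 1 follows.

*Step 2: $(*)$ holds at every dense point.* Enumerate $\mathcal S$. Let $Z_k\subset Y^*$ be the set where $(*)$ fails when only the first $k$ curves are used. Decreasing chains of subspaces stabilize, so the set where $(*)$ fails is $Z=\bigcap Z_k$. It is invariant and $\nu$-null.

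The form $\omega$ on cocycles is polynomial in $\sigma$, and $p_\delta$ is the projection onto the kernel of $\operatorname{Ad}\sigma(\delta)-1$ along its image. So membership in $Z_k$ is decided from the real matrix coordinates of $\sigma$ by Gaussian elimination. Thus $Z_k$ is the intersection of $Y^*$ with a finite Boolean combination of algebraic sets.

Each irreducible component $Y'$ of the Zariski closure of $Y^*$ has dimension $d(H)$ and contains a nonempty open subset of $Y^*$. Suppose every $Z_k\cap Y'$ were Zariski dense in $Y'$. Then each would contain all of $Y^*\cap Y'$ outside a proper algebraic subset, and $Z$ would have positive measure.

Hence the Zariski closure of $Z$ is an invariant algebraic set of dimension less than $d(H)$. By Proposition 4.1, it contains no dense point.

*Step 3: $(*)$ implies (a) and (b).* The $\omega$-orthogonal of the span in (a) is $\mathcal K_\sigma=0$.

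If all $N_\delta$ preserve $U$, they also preserve $U^\omega$. For $w\in U\cap U^\omega$, (5.1) gives $|e_\delta w|^2=0$ for all $\delta$, so $w=0$. The projection onto $U$ along $U^\omega$ therefore exists and lies in $\mathcal B_\sigma\subset\operatorname{End}_H(\mathfrak h)$. Take $\mathfrak n$ to be its image in $\mathfrak h$. ∎

### Generic points

For $h\in U(n)$, let $\mathfrak a(h)$ be the Lie algebra of $\overline{\langle h\rangle}$.

For a closed subgroup $\Lambda$ of the diagonal torus, let $\mathcal E_\Lambda\subset U(n)$ be the set of conjugates of elements of $\Lambda$. There are countably many such sets. Each is algebraic, because the characteristic polynomials of elements of the complexification $\Lambda_{\mathbb C}$ form a closed subvariety of the space of characteristic polynomials of invertible matrices.

Let $Q\subset Y^*$ be a connected analytic submanifold containing a dense point. Call $\sigma\in Q$ **generic** if it is dense and, for all $\delta\in\mathcal S$ and all $\Lambda$,
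$$\sigma(\delta)\in\mathcal E_\Lambda\ \Longrightarrow\ y(\delta)\in\mathcal E_\Lambda\ \text{ for all }y\in Q .$$
The non-generic points lie in countably many $H$-invariant algebraic sets, none of which contains $Q$. By Baire's theorem, the generic points form a dense subset of $Q$.

**Lemma 5.3.** *Let $\sigma\in Q$ be generic, let $\delta\in\mathcal S$, and put $h_0=\sigma(\delta)$.*

(a) *For all $v\in T_\sigma Q$, we have $e_\delta[v]\in\mathfrak a(h_0)$.*

(b) *For each $X\in\mathfrak a(h_0)$, there is an analytic $\mathfrak u(n)$-valued function $\tilde X$ near $h_0$ such that $\tilde X(h_0)=X$ and $\tilde X(y(\delta))\in\mathfrak a(y(\delta))$ for all generic $y\in Q$ near $\sigma$.*

*Proof.* Choose a basis in which $h_0$ is diagonal, and put $\Lambda=\overline{\langle h_0\rangle}$. Write $h_0=\sum\lambda_j\Pi_j$ with distinct $\lambda_j$. For $h$ near $h_0$, let $\Pi_j(h)$ be the spectral projection for the eigenvalues near $\lambda_j$. It is analytic in $h$.

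An element $h\in\mathcal E_\Lambda$ near $h_0$ is conjugate to a diagonal matrix near $h_0$ lying in $w\Lambda$, for some coordinate permutation $w$. If $h$ is close enough, then $h_0\in w\Lambda$, which forces $w\Lambda=\Lambda$. So for $y\in Q$ near $\sigma$,
$$y(\delta)=\sum z_j(y)\,\Pi_j(y(\delta)),\qquad z(y):=\sum z_j(y)\Pi_j\in\Lambda,$$
with each $z_j$ analytic.

The map $p_\delta$ is the restriction to $\mathfrak h$ of $X'\mapsto\sum\Pi_kX'\Pi_k$, and $\Pi_k\dot\Pi_j\Pi_k=0$ for all $j,k$. Differentiating gives $e_\delta[v]=\dot zz^{-1}\in\operatorname{Lie}\Lambda$. This is (a).

If $y$ is also generic, then $\Lambda$ is conjugate into the closed subgroup of $\Lambda$ generated by $z(y)$. Comparing dimensions and numbers of components shows that this subgroup is $\Lambda$. For $X=\sum x_j\Pi_j$, take $\tilde X(h)=\sum x_j\Pi_j(h)$. ∎

By continuity, $\tilde X(y(\delta))$ lies in $\mathfrak h$ and commutes with $y(\delta)$ for all $y\in Q$ near $\sigma$. So twisting by $\exp t\tilde X(y(\delta))$ defines an analytic map
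$$(y,t)\mapsto\Phi_t(y)\in Y. \tag{5.2}$$
Its velocity at $(\sigma,0)$ represents $\pm t_\delta X$. For generic $y$, the point $\Phi_t(y)$ lies in the closure of the orbit of $y$ under the Dehn twist along $\delta$.

## 6. Orbit closures

*Proof of Theorem A(1).* Take $H=H_\rho$, so that $\rho$ is dense. Let $\mathcal C\subset Y$ be the closure of its $(\Gamma\times H)$-orbit.

Consider the connected analytic submanifolds of $Y^*$ that lie in $\mathcal C$ and contain a dense point. The point $\{\rho\}$ is one. Choose such a submanifold $Q$ of maximal dimension, and let $\sigma\in Q$ be generic. We will show that $Q$ is open in $Y$.

The maps (5.2) take values in $\mathcal C$ for generic $y$, hence for all $y$. Their velocities at $(\sigma,0)$ must be tangent to $Q$. Otherwise such a map would be an immersion near $(\sigma,0)$, and would give a larger submanifold of $\mathcal C$ through $\sigma$. For the same reason, the conjugation directions are tangent to $Q$.

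Hence $U=T_\sigma Q/B^1(\pi,\mathfrak h_\sigma)$ satisfies
$$t_\delta\,\mathfrak a(\sigma(\delta))\subset U\quad\text{for all }\delta\in\mathcal S. \tag{6.1}$$
By Lemma 5.3(a), all $N_\delta$ preserve $U$. By Proposition 5.2(b), $U=H^1(\pi,\mathfrak n_\sigma)$ for an $H$-submodule $\mathfrak n$.

Let $L$ be the largest closed connected subgroup of $H$ whose Lie algebra lies in $\mathfrak n$. It exists and is normal: its Lie algebra is the sum of $[\mathfrak n,\mathfrak n]$ and the largest rational subspace of $\mathfrak n\cap\mathfrak z$.

If $\delta$ is free at $\sigma$, then $t_\delta$ is injective, and (6.1) gives $\mathfrak a(\sigma(\delta))\subset\mathfrak n$. So $\sigma(\delta)$ has finite order in $H/L$. By Selberg's lemma, torsion in a finitely generated linear group has bounded order. So there is $k\ge1$ such that
$$\sigma(\delta)^k\in L\quad\text{whenever }\delta\in\mathcal S\text{ is free at }\sigma. \tag{6.2}$$

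Suppose $L\ne H^\circ$. Lemma 5.1 gives $\delta_0$, free at $\sigma$, and a nonzero $X\in(\operatorname{Lie}L)^\perp$ fixed by $\sigma(\delta_0)$. Consider the set of $y\in Y$ such that either

- $y(\delta_0)^k\in L$, or
- the map $v\mapsto(v(R),v(\delta_0))$ on $Z^1(F,\mathfrak h_y)$ has rank less than $2\dim H-\dim\mathfrak h^H$.

This set is algebraic. On $Y^*$, the second condition says that $\delta_0$ is not free at $y$. By (6.2), the set contains the $(\Gamma\times H)$-orbit of $\sigma$, and so contains its Zariski closure. By Proposition 4.1, it is a neighbourhood of $\sigma$.

Near $\sigma$, the curve $\delta_0$ remains free, so the first condition holds and $y\mapsto y(\delta_0)$ is a submersion to $H$. Therefore $(\sigma(\delta_0)e^{tX})^k\in L$ for all small $t$. This gives $X\in\operatorname{Lie}L$, a contradiction. Thus $\mathfrak n=\mathfrak h$, and $Q$ is open in $Y$.

The orbit of $\rho$ therefore meets the interior of $\mathcal C$, so $\rho$ is itself an interior point. The same argument applies to any dense $\rho'\in\mathcal C$, whose orbit closure lies in $\mathcal C$. So $\mathcal C$ meets the set of dense representations in a relatively open and closed subset.

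By Lemma 2.2, $\mathcal C$ is the union of the components of $Y$ that meet the orbit. That is, $\mathcal C/H=M_\rho$. The map $\iota$ is continuous and equivariant, and $M_\rho$ is compact. So $\iota(M_\rho)$ is the orbit closure in $M_\beta(G)$. ∎

## 7. Invariant measures

**Proposition 7.1.** *An ergodic $\Gamma$-invariant probability measure on $Y/H$ that is carried by dense representations equals $\nu_\sigma$ for some dense $\sigma$.*

*Proof.* Lift the measure to an $H$-invariant measure $\mu$ on $Y$. It is ergodic for $\Gamma\times H$.

*Step 1: every $H^\circ$-invariant algebraic subset of $Y$ of dimension less than $d(H)$ is $\mu$-null.* The irreducible components of an $H^\circ$-invariant algebraic set are again $H^\circ$-invariant. Choose an irreducible $H^\circ$-invariant algebraic set $Z$ of positive measure and least dimension.

Its translates under $\Gamma\times H$ have equal measure, and distinct translates meet in null sets. So there are finitely many of them. Their union is an invariant algebraic set containing a dense point. By Proposition 4.1, $\dim Z=d(H)$.

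*Step 2: $\mu$ is a positive multiple of $\nu$ on some open set.* Let $Q$ be a connected component of $Y^*$ with $\mu(Q)>0$. Its non-generic points lie in countably many $H^\circ$-invariant semialgebraic sets of dimension less than $d(H)$. These are null for $\nu$, and for $\mu$ by Step 1 applied to their Zariski closures. Choose a generic $\sigma\in Q$ in the support of $\mu$.

Since $Q$ is open, the maps (5.2) are local flows near $\sigma$. By Proposition 5.2(a) and Lemma 5.3(a), the spaces $t_\delta\,\mathfrak a(\sigma(\delta))$ span $W_\sigma$. So the vector fields of finitely many flows (5.2), together with conjugation fields, span the tangent spaces on a connected open neighbourhood $O$ of $\sigma$.

We claim that each flow (5.2) preserves both $\mu$ and $\nu$. Disintegrate either measure over all coordinates other than $B_1$. The Dehn twist acts on each fibre by right multiplication by $A_1$. So almost every conditional measure is right-invariant under $\overline{\langle A_1\rangle}$. The measure is therefore preserved by every Borel map
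$$B_1\mapsto B_1z(A_1),\qquad z(A_1)\in\overline{\langle A_1\rangle}.$$
Take $z(A_1)=\exp t\tilde X(A_1)$ when $A_1$ is near $\sigma(\delta)$ and $\tilde X(A_1)\in\mathfrak a(A_1)$, and take $z(A_1)=1$ otherwise. By Lemma 5.3(b), this map agrees with $\Phi_t$ almost everywhere near $\sigma$. This proves the claim.

The distribution $\mu/\nu$ on $O$ is thus annihilated by a spanning family of smooth vector fields. So $\mu=c\nu$ on $O$ for a constant $c$. We have $c>0$, because $\sigma$ lies in the support of $\mu$.

*Step 3.* Let $O'=(\Gamma\times H)O$. Then $\mu=c\nu$ on $O'$, and $\mu(O')=1$ by ergodicity. The set $O'/H$ lies in $M_\sigma$. By Theorem A(1), it contains every dense point of $M_\sigma$. By Lemma 2.2, it has full $\nu$-measure in $M_\sigma$. So the original measure is $\nu_\sigma$. ∎

*Proof of Theorem A(2).* Let $\rho$ be dense in $H$. Almost every ergodic component of $\nu_\rho$ is carried by dense points of $M_\rho$, so it equals $\nu_\rho$ by Proposition 7.1. Hence $\nu_\rho$ and $\iota_*\nu_\rho$ are ergodic.

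Conversely, let $\mu$ be ergodic on $M_\beta(G)$. The conjugacy class of $H_\rho$ is an invariant Borel function with countably many values. So it is almost surely the class of a single subgroup $H$.

The fibres of $\iota$ on the dense points of $M_\beta(H)$ are the orbits of $N_G(H)/HZ_G(H)$. This group commutes with $\Gamma$. It is finite, since $\operatorname{Lie}N_G(H)=\mathfrak h+\mathfrak g^H$.

Lift $\mu$ by giving equal weight to the points of each fibre. By Proposition 7.1, the ergodic components of the lift have the form $\nu_\rho$. Since $\mu$ is ergodic, almost every one of them pushes forward to $\mu$. ∎

*Proof of Corollary B.* Take a finite cover $T\times G'\to G$, with $T$ a torus and $G'$ simply connected. Then $Y_\beta(G)$ is the union of the images of the sets $T^{2g}\times Y_{\beta'}(G')$, where $\beta'\in Z(G')$ maps to $\beta$. These sets are $\Gamma$-invariant, and they are connected by [AB].

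Each contains a dense tuple $(A,B,B,A,A',B',1,\dots,1)$. Here $A,B$ topologically generate $T\times G'$, and $[A',B']=\beta'$; every element of $G'$ is a commutator. So every component of $M_\beta(G)$ is $\Gamma$-invariant and contains a dense point.

If $\rho$ is dense, $M_\rho$ is therefore its component. If $\rho$ is not dense, $\iota(M_\rho)$ contains no dense point. Now apply Theorem A. ∎

## 8. Invariant differential forms

*Proof of Theorem C.* Take $H=G$, and write $W_\sigma=\bigoplus W_i$ with $W_i=H^1(\pi,(\mathfrak g_i)_\sigma)$. Let $\mathfrak s_\sigma$ be the Lie algebra generated by the $N_\delta$. Let $\alpha$ be an invariant measurable form, pulled back to $Y^*$.

*Step 1: $\mathfrak s_\sigma$ annihilates $\alpha_\sigma$ almost everywhere.* Let $\tau$ be the Dehn twist $B_1\mapsto B_1A_1$, in coordinates adapted to $\delta$. The derivative $d\tau^k_\sigma$ changes only the coordinate $v(b_1)$. It adds to it
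$$\operatorname{Ad}B_1\sum_{j=0}^{k-1}(\operatorname{Ad}A_1)^j\,v(a_1)=k\operatorname{Ad}B_1\,p_\delta v(a_1)+O(|v(a_1)|).$$
Let $\tilde Nv$ be the cocycle with $b_1$-coordinate $\operatorname{Ad}B_1\,p_\delta v(a_1)$ and all other coordinates zero. Then $\tilde N$ induces $\pm N_\delta$, and $d\tau_\sigma^k\circ(1-k\tilde N)$ is bounded in $k$.

By Poincaré recurrence, for almost every $\sigma$ the norm of $\alpha_{\tau^k\sigma}$ is bounded along a sequence $k\to\infty$. By invariance, so is $(1-k\tilde N)^*\alpha_\sigma$. This expression is polynomial in $k$, hence constant. So $N_\delta$ annihilates $\alpha_\sigma$.

*Step 2: almost everywhere, $\mathfrak s_\sigma$ contains a rank-one element of each $\mathfrak{sp}(W_i)$.* For $(A,B)\in G^2$, let $c$ be the restriction of $p_Ap_B$ to $\mathfrak g^A$, where $p_A,p_B$ are the projections onto the centralizers. Consider the condition that $c$ has, for each $i$, a simple eigenvalue with eigenvector in $\mathfrak g_i$.

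This condition is a Boolean combination of polynomial equations. It holds on a nonempty open set. To see this, take $A,B$ regular, with $\mathfrak g^B$ obtained from $\mathfrak g^A$ by a rotation in one root $SU(2)$ of each simple factor. The eigenvalues of $c$ other than $1$ are then numbers $\cos^2\theta_i$, one for each factor, and they can be made distinct. Since $G^2$ is irreducible, the condition holds almost everywhere.

By the proof of Lemma 5.1, near each point of $Y^*$ some map $\sigma\mapsto(\sigma(a_j),\sigma(b_j))$ is a submersion. So for almost every $\sigma$ there is a handle $(a,b)=(a_j,b_j)$ that satisfies the condition and has $a$ free at $\sigma$.

The twist formula gives $e_at_a=0$ and $e_bt_a=\pm p_B$. By skew-symmetry of $\omega$, the map $e_at_b$ is minus the transpose of $e_bt_a$. Hence $e_aN_bt_a=-c$. For a symmetric operator $y$ on $\mathfrak g^A$, put $N(y)=t_a\,y\,e_a$. Then
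$$[N_a,[N(y),N_b]]=N(cy+yc).$$
So $N(y)\in\mathfrak s_\sigma$ for every polynomial $y$ in $c$. Take $y$ to be the projection onto a simple eigenline in $\mathfrak g_i$. Identifying $\mathfrak{sp}(W_i)$ with $\operatorname{Sym}^2W_i$, we obtain $0\ne w\in W_i$ with $w^2\in\mathfrak s_\sigma$.

*Step 3: $\mathfrak s_\sigma\supset\bigoplus\mathfrak{sp}(W_i)$ almost everywhere.* Almost every $\sigma$ is dense, so $W_i$ is an irreducible $\mathfrak s_\sigma$-module by Proposition 5.2(b). Let $\mathcal O$ be the orbit of $w$ under the connected group with Lie algebra $\mathfrak s_\sigma$. It spans $W_i$, and $u^2\in\mathfrak s_\sigma$ for every $u\in\mathcal O$.

Let $U\ni w$ be a maximal subspace of $W_i$ with $\operatorname{Sym}^2U\subset\mathfrak s_\sigma$. The bracket $[u^2,x^2]$ is a fixed nonzero multiple of $\omega(u,x)\,ux$. So if $u\in\mathcal O$ is not $\omega$-orthogonal to $U$, then $\operatorname{Sym}^2(U+\mathbb Ru)\subset\mathfrak s_\sigma$, and hence $u\in U$.

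Thus the connected analytic manifold $\mathcal O$ lies in the union of $U$ and its $\omega$-orthogonal in $W_i$, and so lies in one of them. The orthogonal is a proper subspace and $\mathcal O$ spans $W_i$. Therefore $U=W_i$.

The alternating forms annihilated by $\bigoplus\mathfrak{sp}(W_i)$ have the nonzero monomials in the $\omega_i$ as a basis. The coefficients of $\alpha$ in this basis are invariant measurable functions. By ergodicity, they are constant on each component. ∎
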